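# On the lifting of motives to characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Varieties in characteristic $p$ need not lift to characteristic zero, and one may ask whether their motives do. We prove that they need not. For every prime $p$ we construct a smooth projective variety in characteristic $p$ whose motive, with rational coefficients, is not the reduction of any motive in characteristic zero. We also construct motives $\mathsf M$ of weight two such that $\mathsf M\oplus \mathsf M$ lifts and $\mathsf M$ does not.

The obstruction is $p$-adic. The $F$-isocrystals of these motives carry no weakly admissible filtration satisfying Griffiths transversality, whatever the ramification and the Hodge numbers. It follows that no liftable family has the same zeta functions as our family of varieties.

**Contents**

1. Introduction
2. Notation, conventions and recollections
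3. The Hodge filtration of a motive that lifts
4. Kummer modules and their transversal filtrations
5. The tensor product with a supersingular elliptic curve
6. The non-lifting theorem in weight two
7. The non-lifting theorem for a smooth projective variety

## 1. Introduction

**1.1.** Serre showed that a smooth projective variety in characteristic $p>0$ need not lift to characteristic zero [S₂]. The $p$-adic cohomology theories are built so as to do without a lifting. Arabia and Mebkhout [A-M] obtain $p$-adic de Rham cohomology, its coefficients and its operations from local liftings alone. Their guiding principle, which they relate to Grothendieck's theory of motives, is that cohomology behaves as though liftings always existed. They also hope for a Hodge–de Rham spectral sequence in this setting ([A-M], §8.4).

**1.2.** For motives themselves the principle becomes a question: *does every motive in characteristic $p$ lift to characteristic zero?* Van Dobben de Bruyn records it as open [vD₂]. He answered a geometric form of it by constructing a surface that is not dominated by any liftable smooth proper variety [vD₁]. His obstruction, like those of Serre and of Esnault–Srinivas–Stix [E-S-S], rests on the fundamental group.

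A motive with rational coefficients retains neither the fundamental group, nor the ring structure of cohomology, nor torsion. Moreover a lifting of it may be cut out of any variety, in any degree, and its endomorphisms need not lift.

**1.3.** We show that the answer is nevertheless negative. Liftings are defined in 2.2.1.

**Theorem (7.3.1).** *For every prime $p$ there is a smooth projective variety $X$, over a field finitely generated over $\overline{\mathbb F}_p$, whose motive $h(X)$ does not lift to characteristic zero over any extension of the base field.*

Our $X$ has dimension $22$, and the obstruction lies in $H^{21}(X)$, which has rank $8$. For direct summands of motives of varieties, weight two is enough.

**Theorem (6.1.1).** *For every $p$ and every $g\ge2$ there is a direct summand $\mathsf M_g$, of rank $4g$, of the motive $h^2$ of an abelian variety in characteristic $p$, with the following properties. The motive $\mathsf M_g\oplus\mathsf M_g$ lifts. The motive $\mathsf M_g\oplus\mathsf N$ does not lift for any motive $\mathsf N$ with $\operatorname{rank}H^2(\mathsf N)\le g-2$. In particular $\mathsf M_g$ does not lift.*

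**1.4.** A lifting puts on crystalline cohomology a weakly admissible filtration satisfying Griffiths transversality. Over an algebraically closed field transversality is vacuous, and every isocrystal has a weakly admissible filtration [F-R]. We prove that our $F$-isocrystals, which are defined over function fields, have no such filtration.

Consequently they come from no crystalline Galois representation (7.3.2). This also rules out liftings with good reduction that are cut out of varieties with bad reduction. The obstruction is visible on zeta functions as well (7.4.1).

**1.5.** Here is the mechanism. Consider an extension of a constant isocrystal of slope $3/2$ by one of slope $1/2$, given by a matrix of independent logarithmic differentials. Admissibility requires a Hodge weight $\ge2$ in the quotient and a Hodge weight $\le0$ in the subobject. Transversality forbids two such weights to differ by more than $1$.

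Serre–Tate theory provides extensions of this kind with slopes $1$ and $0$. We shift these slopes by taking the tensor product with a supersingular elliptic curve **over its quaternion algebra**.

That this algebra has no counterpart in characteristic zero is an old observation of Serre, also used in [vD₁] and [E-S-S]. That transversality limits the number of moduli is classical in complex Hodge theory [C-K-T].

**1.6.** The question has a weaker form: is every motive a *direct summand* of one that lifts? Over $\overline{\mathbb F}_p$ the Tate conjecture predicts that it is ([vD₁], Introduction). We do not settle this form. Theorem 6.1.1 shows that the two forms are different, and that the rank of the complement one has to add is unbounded.

**1.7.** Section 3 establishes the obstruction and Section 4 the differential algebra needed to compute it. Section 5 constructs the motives. Sections 6 and 7 prove the two theorems.

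## 2. Notation, conventions and recollections

We write $\mathbb F=\overline{\mathbb F}_p$, $W=W(\mathbb F)$ and $K_0=W[1/p]$. The letter $V$ denotes the ring of integers of a finite extension of $K_0$. Except in 7.4, fields of characteristic $p$ contain $\mathbb F$.

Filtrations are finite, decreasing and indexed by $\mathbb Z$. The *weights* of a filtered space are the integers $i$, counted with multiplicity $\dim\operatorname{gr}^i$. Their sum is $t_H$.

### 2.1. $F$-isocrystals and Hodge filtrations

Let $k$ be a field with a finite $p$-basis and let $C(k)$ be a Cohen ring of $k$. We view an $F$-isocrystal over $k$ as a finite-dimensional $C(k)[1/p]$-vector space with its connection $\nabla$ and its Frobenius $\varphi$. Pullback along $k\subset k'$ is computed with any lifting $C(k)\to C(k')$.

The sum of the slopes is $t_N$. For $Y$ smooth and projective over $k$, we write $H^n(Y)$ for its crystalline $F$-isocrystal.

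**Definition 2.1.1.** A *Hodge filtration* of an $F$-isocrystal $H$ over $k$ is a filtration of $H\otimes L$, for some finite extension $L$ of $C(k)[1/p]$, such that:

- **(T)** $\nabla \mathrm{Fil}^i\subset \mathrm{Fil}^{i-1}\otimes\widehat\Omega^1_{C(k)/W}$ for all $i$;
- **(A)** $t_H(H)=t_N(H)$, and $t_H(H')\le t_N(H')$ for every sub-$F$-isocrystal $H'$.

It is *polarized of weight two* if there is a nondegenerate symmetric pairing of $F$-isocrystals $Q:H\otimes H\to\mathbf 1(-2)$ with $(\mathrm{Fil}^i)^\perp=\mathrm{Fil}^{3-i}$.

Condition (A) implies $t_H\ge t_N$ for every quotient of $H$.

### 2.2. Motives and their liftings

A motive is a triple $\mathsf M=(Y,e,j)$. Here $Y$ is smooth, projective and equidimensional, $e$ is an idempotent correspondence with rational coefficients, and $j\in\mathbb Z$. We put $H^n(\mathsf M)=eH^{n+2j}(Y)(j)$.

Correspondences are taken modulo homological equivalence, crystalline in characteristic $p$ and de Rham in characteristic zero. Our examples are Chow motives, and the non-lifting statements hold a fortiori for Chow motives.

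**Definition 2.2.1.** A motive $\mathsf M$ over $k$ *lifts* if there exist:

1. a discrete valuation ring $R$ of characteristic zero whose residue field $k'$ is an extension of $k$;
2. a smooth projective $R$-scheme $\mathcal Y$;
3. a motive $(\mathcal Y_{\operatorname{Frac}R},e,j)$ whose specialization is isomorphic to $\mathsf M_{k'}$.

### 2.3. Four theorems

**Theorem 2.3.1** (Berthelot–Ogus; [B-O], §§2–3, and [O], §3). *Let $\mathfrak S$ be a smooth affine formal $W$-scheme. Let $\mathcal Y$ be smooth and projective over $\mathfrak S\otimes_WV$, with reduction $Y_0$. There is a horizontal isomorphism*
$$H^n_{\rm dR}(\mathcal Y/\mathfrak S\otimes V)[1/p]\simeq H^n_{\rm cris}(Y_0/\mathfrak S)\otimes_WV[1/p],$$
*compatible with base change, cup products, traces and Chern classes.*

**Theorem 2.3.2** ([Fa], [Ts]). *Consider a smooth projective scheme over a complete discrete valuation ring of mixed characteristic with perfect residue field. The crystalline cohomology of its special fibre, with the Hodge filtration of its generic fibre, satisfies* (A).

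**Theorem 2.3.3** (Epp [Ep]; Stacks Project, Tag 09F9). *Let $W\subset O$ be an extension of discrete valuation rings such that $\mathbb F$ is the largest perfect subfield of the residue field of $O$. For some $V$, the local rings at the maximal ideals of the normalization of $O\otimes_WV$ have ramification index one over $V$.*

Let $A_0$ be an ordinary abelian variety over $\mathbb F$, and write $H^1(A_0)=H_0\oplus H_1$ with $H_i$ of slope $i$. The Serre–Tate lattice $\operatorname{Hom}(T_pA_0\otimes T_pA_0^t,\mathbb Z_p)$ is a lattice in the space of maps $N:H_1\to H_0$ with $N\varphi=p\varphi N$.

**Theorem 2.3.4** (Serre–Tate, Katz; [Ka], Theorems 2.1 and 3.7.1, and §4). *Let $N_1,\dots,N_s$ lie in this lattice and put $q_i=1+t_i$. Consider the deformation of $A_0$ over $W[[t_1,\dots,t_s]]$ with Serre–Tate parameter $\prod q_i^{N_i}$.*

1. *An endomorphism of $A_0$ lifts if it commutes with the $N_i$. A polarization lifts if its alternating form satisfies $\langle N_ix,y\rangle+\langle x,N_iy\rangle=0$ for all $i$.*
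2. *After inverting $p$, the first de Rham cohomology of the deformation is $(H_0\oplus H_1)\otimes_W W[[t]]$, with connection $d+\sum N_i\,d\log q_i$. Its unit-root part is spanned by $H_0$.*

## 3. The Hodge filtration of a motive that lifts

### 3.1. The case of a smooth base

**Proposition 3.1.1.** *Let $\mathcal S$ be an irreducible smooth affine $V$-scheme whose special fibre is irreducible, with function field $k$. Let $\mathcal Y\to\mathcal S$ be smooth and projective of relative dimension $d$, with fibre $Y$ over $k$. Let $\xi$ be a rational combination of vector bundles on $\mathcal Y\times_{\mathcal S}\mathcal Y$ such that $e=\mathrm{ch}_d(\xi)$ is idempotent on the de Rham cohomology of the generic fibre.*

*Then every $H^n(Y,e,j)$ has a Hodge filtration. For $n=2$ it is polarized of weight two.*

*Proof.* Smooth affine formal liftings are unique up to isomorphism. So the completion of $\mathcal S$ has the form $\mathfrak S\otimes_WV$. Take for $C(k)$ the completed local ring of $\mathfrak S$ at its generic point, and put $L=C(k)\otimes_WV[1/p]$.

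By 2.3.1, $H^*(Y)\otimes L$ is the de Rham cohomology of $\mathcal Y_L$ with its Gauss–Manin connection. Its Hodge filtration satisfies (T), by Griffiths transversality. The idempotent $e$ is a filtered endomorphism of $F$-isocrystals, so (T) holds on its image.

Choose a lifting $C(k)\to W(\bar k)$ and apply 2.3.2 to the pullback of $\mathcal Y$ to $W(\bar k)\otimes_WV$. Condition (A) passes to direct summands and to Tate twists. A sub-$F$-isocrystal over $k$ has the same $t_H$ and $t_N$ as its pullback to $\bar k$. This proves (A).

Finally, a relatively ample class gives a Lefschetz decomposition of $H^{2+2j}(Y)$ into sub-$F$-isocrystals. Let $Q$ be the sum of the Lefschetz pairings on the summands, with the Hodge–Riemann signs. Embed the function field of $\mathcal S$ in $\mathbb C$. Then $Q$ becomes a polarization, and the image of $e$ becomes a rational Hodge substructure. Hence $Q$ is nondegenerate on this image, and the filtration of the image is self-dual. ∎

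### 3.2. The general case

**Theorem 3.2.1.** *Let $\mathsf M$ be a motive over a field $k_0$ finitely generated over $\mathbb F$. Suppose that $\mathsf M$ lifts over some extension of $k_0$. Then there is a finitely generated extension $k_1$ of $k_0$ such that every $H^n(\mathsf M_{k_1})$ has a Hodge filtration, polarized of weight two if $n=2$.*

*Proof.* Let $R,\mathcal Y,e,j$ be as in 2.2.1. We may assume that $R$ is complete, so that it contains $W$.

The Chern character is rationally an isomorphism, and $\mathcal Y\times_R\mathcal Y$ is regular. So $e$ is the restriction of $\mathrm{ch}_d(\xi)$ for a rational combination $\xi$ of vector bundles on $\mathcal Y\times_R\mathcal Y$. The restriction of $\mathrm{ch}_d(\xi)$ to the special fibre is the specialization of $e$.

The pair $(\mathcal Y,\xi)$ descends to a finitely generated $W$-subalgebra $\Lambda\subset R$. Let $\mathfrak p$ be the prime of $\Lambda$ below the maximal ideal of $R$. Enlarge $\Lambda$ so that the residue field $\kappa(\mathfrak p)$ contains $k_0$ and a field of definition of the isomorphism in 2.2.1 and of its inverse. Identities between cohomology classes can be checked after a field extension. So the fibre of $(\mathcal Y,\mathrm{ch}_d(\xi),j)$ at $\mathfrak p$ is isomorphic to $\mathsf M_{\kappa(\mathfrak p)}$.

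Blow up the maximal ideal of $\Lambda_{\mathfrak p}$, normalize, and localize at a generic point of the exceptional divisor. This gives a discrete valuation ring $O$ dominating $\Lambda_{\mathfrak p}$ and essentially of finite type over $W$. Its residue field is finitely generated over $\mathbb F$.

By 2.3.3, $O$ is dominated by a discrete valuation ring $O'$ that is essentially of finite type and of ramification index one over some $V$. Since $\mathbb F$ is perfect, $O'$ is the local ring of a smooth $V$-scheme $\mathcal S$ at a generic point of its special fibre. After shrinking, $\mathcal S$ maps to $\operatorname{Spec}\Lambda$ and satisfies the hypotheses of 3.1.1. Take for $k_1$ the residue field of $O'$. ∎

## 4. Kummer modules and their transversal filtrations

### 4.1. The logarithmic volume form is not exact

Put $\kappa_s=\operatorname{Frac}\mathbb F[[t_1,\dots,t_s]]$ and $q_i=1+t_i$. Take for $C(\kappa_s)$ the $p$-adic completion of $W[[t]]_{(p)}$. In this section $\kappa$ is a finitely generated extension of $\kappa_s$, and $L$ is a finite extension of $C(\kappa)[1/p]$.

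Choose a transcendence basis $z=(z_l)$ of $\kappa/\kappa_s$. Let $C'$ be the completion of $C(\kappa_s)[z]_{(p)}$, and choose a lifting $C'\to C(\kappa)$. Then $L$ is finite over $C'[1/p]$.

The derivations $\partial_i=q_i\,\partial/\partial q_i$, with $\partial_iz_l=0$, extend uniquely to commuting derivations of $L$. We call an element *constant* if all the $\partial_i$ kill it, and we write $\mathcal C\supset K_0$ for the field of constants.

**Lemma 4.1.1.** *The element $1$ does not belong to $\partial_1L+\dots+\partial_sL$.*

*Proof.* The trace commutes with the $\partial_i$, so we may take $L=C'[1/p]$. Let $\sigma$ be the Frobenius lifting with $\sigma(q_i)=q_i^p$ and $\sigma(z_l)=z_l^p$.

Since $(q,z)$ is a $p$-basis of $\kappa_s(z)$, each $f\in C'$ is uniquely a sum $\sum\sigma(c_{a,b})q^az^b$ with exponents in $[0,p-1]$. Let $\psi(f)=c_{0,0}$ be Dwork's operator. From $\partial_i\sigma=p\sigma\partial_i$ we get $\psi\partial_i=p\,\partial_i\psi$.

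If $1=\sum\partial_if_i$, then $1=p^n\sum\partial_i\psi^n(f_i)$ for all $n$. The right side tends to $0$, because $\psi$ and the $\partial_i$ preserve $C'$. ∎

**Corollary 4.1.2.**

1. *A nonzero constant is not of the form $\partial_if$.*
2. *Let $\mathfrak n$ be a $\mathcal C$-vector space with basis $N_1,\dots,N_s$, and let $u\in\mathfrak n\otimes L$. Then the $N_i+\partial_iu$ form a basis of $\mathfrak n\otimes L$.*

*Proof.* The first assertion follows from the lemma on dividing by the constant.

For the second, write $u=\sum u_jN_j$. Consider the de Rham complex of $L$ for the $\partial_i$, with closed basis $\eta_i=d\log q_i$. The form
$$\bigwedge_j(\eta_j+du_j)=\det(\delta_{ij}+\partial_iu_j)\,\eta_1\wedge\dots\wedge\eta_s$$
differs from $\eta_1\wedge\dots\wedge\eta_s$ by an exact form. It is therefore nonzero by 4.1.1. ∎

### 4.2. Kummer modules

**Definition 4.2.1.** Let $H_0,H_1$ be finite-dimensional $\mathcal C$-vector spaces. Let $\mathfrak n\subset\operatorname{Hom}(H_1,H_0)$ be a subspace with basis $N_1,\dots,N_s$. The *Kummer module* of $\mathfrak n$ is $H=(H_0\oplus H_1)\otimes L$ with the operators $\nabla_i=\partial_i+N_i$.

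We keep the letters $H_0,H_1,\mathfrak n$ for the extensions of scalars to $L$. We regard $H_0$ as a submodule of $H$ and $H_1$ as the quotient.

For a subspace $F\subset H$, put $F_0=F\cap H_0$ and let $F_1$ be the image of $F$ in $H_1$. We call $F$ *horizontal* if the $\nabla_i$ preserve it. A filtration is *transversal* if $\nabla_i\mathrm{Fil}^j\subset\mathrm{Fil}^{j-1}$ for all $i$ and $j$.

For an $L$-linear map $u:H_1\to H_0$ and for $x\in H_1$ we have
$$\nabla_i\big((1+u)x\big)=(1+u)\,\partial_ix+(N_i+\partial_iu)\,x.\tag{$*$}$$

**Lemma 4.2.2.** *If $F$ is horizontal, then $\mathfrak nF_1\subset F_0$.*

*Proof.* The spaces $F_0$ and $F_1$ are stable under the $\partial_i$, so their reduced echelon bases are constant.

Let $x\in F_1$ be constant, and let $\alpha$ be a constant linear form on $H_0$ that vanishes on $F_0$. Choose $y\in H_0$ with $x+y\in F$. Then $\nabla_i(x+y)=N_ix+\partial_iy$ lies in $F_0$. So the constant $\alpha(N_ix)$ equals $-\partial_i\alpha(y)$, and it vanishes by 4.1.2(1). ∎

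**Proposition 4.2.3.** *Suppose that $\mathfrak n=\operatorname{Hom}(H_1,H_0)\ne0$, and give $H$ a transversal filtration. Let $a$ be the smallest weight of $H_0$ and $b$ the largest weight of $H_1$. Then $b\le a+1$.*

*Proof.* Choose a filtered section $1+u:H_1\to H$ and a nonzero $x\in\mathrm{Fil}^bH_1$. The left side of $(*)$ lies in $\mathrm{Fil}^{b-1}$. Hence $\partial_ix\in\mathrm{Fil}^{b-1}H_1$, and so $(N_i+\partial_iu)x\in\mathrm{Fil}^{b-1}H_0$. By 4.1.2(2) these vectors span $H_0$. ∎

## 5. The tensor product with a supersingular elliptic curve

### 5.1. The construction

Let $E$ be a supersingular elliptic curve over $\mathbb F$. Put $\mathcal O_D=\operatorname{End}(E)$, $D=\mathcal O_D\otimes\mathbb Q$ and $U=H^1(E)$. The isocrystal $U$ has rank $2$ and slope $1/2$. We pass between left and right $D$-modules by the standard involution $d\mapsto\bar d$.

Let $D$ act, up to isogeny, on an abelian variety $A$. Then $D\otimes D\simeq\operatorname{End}_{\mathbb Q}(D)\simeq M_4(\mathbb Q)$ acts on $h^1(A)\otimes h^1(E)$. The motive
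$$\mathsf M(A)=h^1(A)\otimes_Dh^1(E)$$
is the image of an idempotent of rank one in $M_4(\mathbb Q)$. It is a direct summand of $h^2(A\times E)$.

Let $A_0$ be a polarized ordinary abelian variety over $\mathbb F$, with $H^1(A_0)=H_0\oplus H_1$. Let $D\subset B\subset\operatorname{End}(A_0)\otimes\mathbb Q$ be subalgebras, and assume that the Rosati involution induces the standard involution of $D$. Let $\mathfrak n$ be the space of $B$-linear maps $N:H_1\to H_0$ with $\langle Nx,y\rangle+\langle x,Ny\rangle=0$, and let $s$ be its dimension.

The space $\mathfrak n$ is a sub-isocrystal of $\operatorname{Hom}(H_1,H_0)$, which is isoclinic of slope $-1$. By Dieudonné–Manin it has a basis $N_1,\dots,N_s$ in the Serre–Tate lattice.

The polarization and an order of $B$ lift to the deformation of 2.3.4, which is therefore algebraizable. Let $A$ be its fibre over $\kappa_s$. This is an ordinary abelian variety with an action of $B$ up to isogeny.

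Put $M_i=H_i\otimes_DU$. By 2.3.4,
$$H^2(\mathsf M(A))=(M_0\oplus M_1)\otimes_W C(\kappa_s),\qquad\nabla=d+\sum N_i\,d\log q_i .$$
Here $M_0$ spans a sub-$F$-isocrystal of slope $1/2$, and the quotient has slope $3/2$.

Since $D\otimes K_0\simeq\operatorname{End}(U)$, Morita equivalence gives $H_i\simeq U\otimes M_i$ as $D\otimes K_0$-modules. It identifies $D$-linear maps $H_1\to H_0$ with arbitrary linear maps $M_1\to M_0$.

The form $\langle\ ,\ \rangle$ is the product of the alternating form of $U$ with a symmetric form on $M_0\oplus M_1$. This symmetric form makes $M_0$ and $M_1$ isotropic and dual to each other. The condition $\langle Nx,y\rangle+\langle x,Ny\rangle=0$ says that $N:M_1\to M_0=M_1^\vee$ is skew.

### 5.2. The two examples

Let $E'$ be an ordinary elliptic curve over $\mathbb F$ and put $K=\operatorname{End}(E')\otimes\mathbb Q$. The prime $p$ splits in $K$. Let $\tau,\bar\tau:K\to\mathbb Q_p$ be the characters by which $K$ acts on the lines of slopes $0$ and $1$ in $H^1(E')$.

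Polarize $E'\otimes_{\mathbb Z}\mathcal O_D\simeq E'^4$ by the positive form $\operatorname{Trd}(x\bar y)$. Both $D$, by left multiplication, and $K$ act on it up to isogeny. The two actions commute, and the Rosati involution is conjugation on each algebra.

**Example 5.2.1 (orthogonal case).** Take $A_0=(E'\otimes\mathcal O_D)^g$ and $B=D$, and put $\mathsf M_g=\mathsf M(A)$. The spaces $M_0$ and $M_1$ have dimension $m=2g$. The space $\mathfrak n$ consists of **all** skew maps $M_1\to M_1^\vee$, so $s=m(m-1)/2$.

**Example 5.2.2 (unitary case).** Take $A_0=(E'\otimes\mathcal O_D)^2$ and $B=D\otimes K$, where $\lambda\in K$ acts by $(\lambda,\bar\lambda)$.

Write $M_i=P_i\oplus P_i'$ for the eigenspaces of $\tau$ and $\bar\tau$. Each of these four spaces has dimension $2$. The symmetric form identifies $P_1'=P_0^\vee$ and $P_0'=P_1^\vee$, and
$$\mathfrak n=\{(\theta,-{}^t\theta):\ \theta\in\operatorname{Hom}(P_1,P_0)\},\qquad s=4 .$$

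For odd $w\ge3$, consider the $F$-isocrystal of rank $8$
$$H_w=H^1(E)\otimes_DH^1(A)\otimes_KH^1(E')\otimes_K\dots\otimes_KH^1(E'),$$
with $w-2$ factors $H^1(E')$. These constant factors leave the connection unchanged and add $w-2$ to the slopes of the $\bar\tau$-part. So $H_w=P\oplus P'$, with subobjects $P_0,P_0'$, quotients $P_1,P_1'$, and the following slopes.

| $P_0$ | $P_1$ | $P_0'$ | $P_1'$ |
|---|---|---|---|
| $1/2$ | $3/2$ | $w-3/2$ | $w-1/2$ |

### 5.3. Fields of definition

In each example, $A$ and the action of $B$ descend to a subfield $k_0\subset\kappa_s$ finitely generated over $\mathbb F$. So do the motives. So do the subobjects $M_0,P,P',P_0,P_0'$, since they are defined by the action of $K\otimes\mathbb Q_p$ and by the unit-root part of $H^1(A)$.

Suppose given a Hodge filtration over a finitely generated extension $k_1$ of $k_0$. Pull it back to a compositum $\kappa$ of $k_1$ and $\kappa_s$ over $k_0$. The field $\kappa$ is finitely generated over $\kappa_s$, so we are in the setting of Section 4.

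Our $F$-isocrystals become the Kummer modules of $\mathfrak n\otimes_{K_0}\mathcal C$, and the filtration is transversal. The conditions (A) persist for the subobjects defined over $k_1$. We make this pullback in 6.2 and 7.1 without further comment.

## 6. The non-lifting theorem in weight two

### 6.1. The statement, and the lifting of $\mathsf M_g\oplus\mathsf M_g$

**Theorem 6.1.1.** *Let $g\ge2$.*

1. *The motive $\mathsf M_g\oplus\mathsf M_g$ lifts.*
2. *Let $\mathsf N$ be a motive over an extension of $k_0$, with $\operatorname{rank}H^2(\mathsf N)\le g-2$. Then $\mathsf M_g\oplus\mathsf N$ does not lift.*

*Proof of* (1). Over $\bar k_0$, the ordinary variety $A$ has a canonical lifting, to which all its endomorphisms lift. By Deuring [De], $E$ lifts over some $V$ together with a non-scalar endomorphism. This endomorphism generates a quadratic field $K'\subset D$.

Thus $h^1(A)\otimes h^1(E)$ lifts over $W(\bar k_0)\otimes_WV$ with its action of $K'\otimes K'\simeq K'\times K'$. Write $D=K'\oplus K'\jmath$, where $\jmath$ conjugates $K'$. The two idempotents of $K'\otimes K'$ act on $D$ as the projections onto these summands, so they have rank two in $M_4(\mathbb Q)$. The image of either one is a lifting of $\mathsf M_g\oplus\mathsf M_g$. ∎

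The motive $\mathsf N$ descends to a finitely generated extension of $k_0$. So (2) follows from 3.2.1 and the next proposition.

### 6.2. The absence of a polarized Hodge filtration

**Proposition 6.2.1.** *Let $k_1$ be finitely generated over $k_0$, and let $M=H^2(\mathsf M_g)$ over $k_1$. Let $T$ be an $F$-isocrystal over $k_1$ of rank $r\le g-2$. Then $H=M\oplus T$ has no Hodge filtration polarized of weight two.*

*Proof.* Suppose it has one, with pairing $Q$. Recall that $m=2g$.

*Step 1: the pairing.* We have $Q(M_0,M_0)=0$, because $M_0\otimes M_0$ has slope $1\ne2$.

The dual $M^\vee$ is again the Kummer module of all skew maps, with submodule $M_1^\vee$. The skew maps send a nonzero vector onto a space of dimension $m-1$. By 4.2.2, a horizontal subspace of $M^\vee$ of dimension less than $m-1$ therefore lies in $M_1^\vee$.

This applies to the image of $T\to M^\vee$, so $Q(T,M_0)=0$. Hence $M_0^\perp=M_0\oplus T$, and $Q$ pairs $M_0$ perfectly with $M_1=H/M_0^\perp$.

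This pairing is constant, because $Q$ is horizontal. For constant $x,y\in M_1$ we have
$$\partial_iQ(x,y)=Q(N_ix,y)+Q(x,N_iy).$$
The right side is constant, so it vanishes by 4.1.2(1). Thus the $N_i$ are skew for $Q$, and by dimension $\mathfrak n$ is the space of all $Q$-skew maps.

The same identity shows that $Q$ is constant on $M_1$. Replacing $M_1$ by the graph of a constant map, we may assume that it is isotropic. The isotropic complements of $M_0$ in $M$ are then the spaces $(1+u)M_1$ with $u\in\mathfrak n$.

*Step 2: the image of $\mathrm{Fil}^2\cap M$ in $M_1$ has dimension at most one.* Suppose that $x,y\in\mathrm{Fil}^2\cap M$ have independent images $\bar x,\bar y$. They span an isotropic plane, so $x=(1+u)\bar x$ and $y=(1+u)\bar y$ for some $u\in\mathfrak n$.

Since $\nabla_ix\in\mathrm{Fil}^1=(\mathrm{Fil}^2)^\perp$, formula $(*)$ gives
$$0=Q(\nabla_ix,y)=Q\big((N_i+\partial_iu)\bar x,\bar y\big).$$
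By 4.1.2(2), every alternating form then vanishes on $(\bar x,\bar y)$. This is impossible.

*Step 3: the weights of $M_0$.* By self-duality, $a\mapsto2-a$ exchanges the weights of $M_0$ with those of $H/M_0^\perp$. Let $b$ be the largest weight of $H/M_0^\perp$, so that $2-b$ is the smallest weight of $M_0$. Since $t_H(M_0)\le t_N(M_0)=m/2$, we have $b\ge2$.

We claim that at least $m-r-1$ weights of $M_0$ are $\ge b-1$. Note that $\mathrm{Fil}^j\cap M$ has codimension at most $r$ in $\mathrm{Fil}^j$.

Suppose first that $b=2$. By Step 2, the image of $\mathrm{Fil}^2$ in $H/M_0^\perp$ has dimension at most $r+1$. So at most $r+1$ weights of $M_0$ are $\le0$, as claimed.

Suppose now that $b\ge3$. Choose $x\in\mathrm{Fil}^b$ with nonzero image $\bar x\in M_1$, and a constant $y_0\in M_0$ with $Q(\bar x,y_0)\ne0$. Then $M_0=\mathfrak n\bar x\oplus Ly_0$. So the component of $x$ in $M$ is
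$$x'=(1+u)\bar x+cy_0,\qquad u\in\mathfrak n,\quad c\in L .$$

Modulo the space $(1+u)M_1+Ly_0$, which contains $x'$, we have $\nabla_ix'\equiv(N_i+\partial_iu)\bar x$. By 4.1.2(2) these classes span a space of dimension $m-1$. Hence $x$ and the $\nabla_ix$ span a subspace of $\mathrm{Fil}^{b-1}$ of dimension at least $m$.

It follows that $\dim(\mathrm{Fil}^{b-1}\cap M)\ge m-r$. As $b-1\ge2$, Step 2 gives $\dim(\mathrm{Fil}^{b-1}\cap M_0)\ge m-r-1$. This proves the claim.

*Step 4: conclusion.* We obtain
$$t_H(M_0)\ge(m-r-1)(b-1)+(r+1)(2-b)=(m-2r-2)(b-2)+(m-r-1)\ge g+1 .$$
This contradicts $t_H(M_0)\le t_N(M_0)=g$. ∎

## 7. The non-lifting theorem for a smooth projective variety

We need an example that is the whole of a cohomology group. We use the unitary example, whose odd weight allows us to isolate it by a parity argument.

### 7.1. The absence of a Hodge filtration

Let $H=P\oplus P'$ be the Kummer module of Example 5.2.2, with $H_i=P_i\oplus P_i'$. Both $P$ and $P'$ satisfy the hypothesis of 4.2.3. For a subspace $F\subset H$ put $\delta(F)=\dim F_1-\dim F_0$.

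**Lemma 7.1.1.** *Let $F\ne0,H$ be horizontal. Then $\delta(F)\le-1$, unless $(F_0,F_1)$ is $(P_0,P_1)$ or $(P_0',P_1')$.*

*Proof.* This is clear if $F_1=0$ or $F_0=H_0$, so assume neither holds.

Let $(v,v')\in F_1\subset P_1\oplus P_0^\vee$, and let $(\alpha,\alpha')\in H_0^\vee=P_0^\vee\oplus P_1$ annihilate $F_0$. By 4.2.2 we have $\alpha(\theta v)=v'(\theta\alpha')$ for every $\theta$. That is,
$$\alpha\otimes v=v'\otimes\alpha' .$$

Suppose that some element of $F_1$ has $v\ne0$ and $v'\ne0$. Then the annihilator of $F_0$ is the line through $(v',v)$. The same relation shows that $F_1$ is the line through $(v,v')$. So $\delta(F)=-2$.

Otherwise $F_1$ lies in $P_1$ or in $P_1'$. If it lies in $P_1$, then $F_0\supset\mathfrak nF_1=P_0$. So $\dim F_1\le2\le\dim F_0$, and $\delta(F)=0$ only in the stated case. The case of $P_1'$ is the same. ∎

**Theorem 7.1.2.** *Let $w\ge21$. Then $H_w$ has no Hodge filtration over any finitely generated extension of $k_0$.*

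*Proof.* Suppose it has one. The spaces $H_0$ and $H_1$ have the same dimension, so (A) gives
$$\sum_{j\in\mathbb Z}\delta(\mathrm{Fil}^j)=t_H(H_1)-t_H(H_0)\ge t_N(H_1)-t_N(H_0)=4.\tag{$**$}$$

The subobject $P_0$ has $t_H\le1$, so $H$ has a weight $\le0$. The quotient $P_1'$ has $t_H\ge2w-1$, so $H$ has a weight $\ge w$. Thus the set $J$ of indices $j$ with $\mathrm{Fil}^j\ne0,H$ contains $1,\dots,w$.

The steps $\mathrm{Fil}^j$ with $j\in J$ and $\mathrm{Fil}^j\ne\mathrm{Fil}^{j-1}$ have distinct dimensions $d\in[1,7]$. Each has $\delta\le\min(d,8-d)$, so together they contribute at most $16$ to $(**)$.

There remain at least $w-7\ge14$ indices in $J$. For these $\mathrm{Fil}^j=\mathrm{Fil}^{j-1}$, so $\mathrm{Fil}^j$ is horizontal by transversality. They cannot all have $\delta\le-1$, since $16-14<4$. By 7.1.1, there is a horizontal step $F=\mathrm{Fil}^i$ with $(F_0,F_1)$ equal to $(P_0,P_1)$ or to $(P_0',P_1')$.

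Projection identifies $F$ with one of the Kummer modules $P,P'$. The other one maps isomorphically onto $\bar H=H/F$. The induced filtrations on $F$ and $\bar H$ are transversal.

Every $\mathrm{Fil}^j$ contains $F$ or is contained in it, and $\delta(F)=0$. So the sum in $(**)$ equals
$$\big(t_H(F_1)-t_H(F_0)\big)+\big(t_H(\bar H_1)-t_H(\bar H_0)\big).$$
By 4.2.3 each bracket is at most $2$, so both are equal to $2$. By 4.2.3 again, $F_0$ has a single weight $c$ and $F_1$ has the single weight $c+1$. Likewise $\bar H_0$ and $\bar H_1$ have single weights $c'$ and $c'+1$.

Since $F$ is a step of the filtration, $c'$ is the smallest weight of $H$. Hence $c'\le0$. The equality $t_H(H)=t_N(H)$ reads $4(c+c'+1)=4w$, so $c\ge w-1$.

But $F_0$ is one of the subobjects $P_0,P_0'$. Condition (A) then gives $2c\le t_N(F_0)\le2w-3$, a contradiction. ∎

### 7.2. The realization of $H_w$ as a cohomology group

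**Lemma 7.2.1.** *Let $\Delta$ be $D$ or $K$. For some $r$ there is a finite subgroup $G\subset GL_r(\Delta)$ that contains $-1$ and spans $M_r(\Delta)$ over $\mathbb Q$.*

*Proof.* Embed $K$ in a cyclotomic field $\mathbb Q(\zeta)$. The roots of unity of this field and the group $\operatorname{Gal}(\mathbb Q(\zeta)/K)$ generate a finite group. By the independence of characters, it spans $\operatorname{End}_K(\mathbb Q(\zeta))$.

For $\Delta=D$ and $p=2$, take the noncommutative group $\operatorname{Aut}(E)$.

For $p$ odd we use, as in [E-S-S], the curve $y^2=x^p-x$, of genus $r=(p-1)/2$. Let $G$ be the group of automorphisms
$$(x,y)\mapsto(a^2x+b,\ ay),\qquad a^2\in\mathbb F_p^\times,\quad b\in\mathbb F_p .$$
It contains the hyperelliptic involution, which acts as $-1$ on the Jacobian.

The first $\ell$-adic cohomology of the curve has dimension $p-1$. The translations have no invariants in it, because the quotient curve is rational. The group $G$ permutes their $p-1$ nontrivial characters transitively. So this representation of $G$ is absolutely irreducible.

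By Burnside's theorem, $G$ spans a subalgebra of dimension $(2r)^2$ of the endomorphism algebra of the Jacobian. This is the largest possible dimension. By [Ta], Theorem 2, the endomorphism algebra is then $M_r(D)$. ∎

**Proposition 7.2.2.** *For every odd $w\ge3$ there is a smooth projective variety $X$ of dimension $w+1$ over $k_0$ with $H^w(X)\simeq H_w$.*

*Proof.* Put $(A_1,\dots,A_w)=(E,A,E',\dots,E')$ and $(\Delta_1,\dots,\Delta_{w-1})=(D,K,\dots,K)$. Choose $G_j\subset GL_{r_j}(\Delta_j)$ as in 7.2.1. Set $r_0=r_w=1$ and $\Gamma=\prod G_j$.

Let $B_j=A_j^{r_{j-1}r_j}$. We view $H^1(B_j)$ as the space of $r_{j-1}\times r_j$ matrices with entries in $H^1(A_j)$. The group $\Gamma$ acts on it by $h\mapsto g_{j-1}hg_j^{-1}$, with $g_0=g_w=1$. This is induced by an action, up to isogeny, on $\mathbf B=\prod B_j$.

The invariants of $\Gamma$ in $\bigotimes_jH^1(B_j)$ are isomorphic to the coinvariants. Since $G_j$ spans $M_{r_j}(\Delta_j)$, the coinvariants are the tensor product over these matrix algebras. By Morita equivalence this is $H_w$.

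The element $-1\in G_j$ acts on $H^{a_1}(B_1)\otimes\dots\otimes H^{a_w}(B_w)$ by $(-1)^{a_j+a_{j+1}}$. So invariants of odd total degree occur only when all the $a_j$ are odd. Therefore
$$H^w(\mathbf B)^\Gamma\simeq H_w,\qquad H^n(\mathbf B)^\Gamma=0\quad\text{for odd }n<w .$$

Replace $\mathbf B$ by an isogenous abelian variety on which $\Gamma$ acts by automorphisms. By the Godeaux–Serre construction ([S₁], Proposition 15), there is a smooth complete intersection $Z$ over $\mathbb F$, of dimension greater than $w$, on which $\Gamma$ acts freely and linearly.

The quotient $X'=(\mathbf B\times Z)/\Gamma$ is smooth and projective. In degrees at most $w$, the cohomology of $Z$ is that of projective space. So
$$H^w(X')=\bigoplus_{i\ge0}H^{w-2i}(\mathbf B)^\Gamma(-i)\simeq H_w .$$
Let $X\subset X'$ be a smooth intersection of hypersurfaces of large degrees, of dimension $w+1$. The weak Lefschetz theorem gives $H^w(X)\simeq H^w(X')$. ∎

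### 7.3. The non-lifting theorem

From now on $X$ is the variety of 7.2.2 for $w=21$.

**Theorem 7.3.1.** *The motive $h(X)$ does not lift, over any extension of $k_0$. In particular, no smooth projective variety that lifts to characteristic zero has the same motive as $X$.*

*Proof.* By 3.2.1, a lifting would give a Hodge filtration of $H^{21}(X)\simeq H_{21}$ over a finitely generated extension of $k_0$. This contradicts 7.1.2. ∎

**Corollary 7.3.2.** *Let $L$ be a complete discretely valued field of characteristic zero whose residue field $k_1$ is finitely generated over $k_0$. Then $H^{21}(X_{k_1})$ is not the $F$-isocrystal of a crystalline representation of $\operatorname{Gal}(\bar L/L)$.*

*Proof.* By Brinon [Br], the $F$-isocrystal of a crystalline representation carries over $L$ a filtration satisfying (T) and (A). Apply 7.1.2. ∎

### 7.4. The zeta functions

Spread $X$ out to a smooth projective family $\mathcal X\to S$. Here $S$ is smooth and geometrically connected over a finite field, and $\mathbb F(S)=k_0$.

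**Corollary 7.4.1.** *Let $\mathcal S'$ be a smooth scheme over the ring of integers of a finite extension of $\mathbb Q_p$. Suppose that its special fibre $S'$ is geometrically connected and dominates $S$. Let $\mathcal Y\to\mathcal S'$ be smooth and projective. Then there is a closed point $x\in S'$ such that*
$$Z(\mathcal Y_x,t)\ne Z(\mathcal X_x,t).$$

*Proof.* The relative crystalline cohomology in degree $21$ of each of the two families over $S'$ is an overconvergent $F$-isocrystal ([La], [Am]). These $F$-isocrystals are pure. Their Frobenius polynomials at closed points are the factors of weight $21$ of the zeta functions of the fibres [K-M].

Suppose that the zeta functions agree at all closed points. By Tsuzuki's Chebotarev theorem, pure overconvergent $F$-isocrystals with the same Frobenius polynomials have the same semisimplification ([Ab], Proposition A.4.1). Moreover, the isocrystal underlying a pure overconvergent $F$-isocrystal is semisimple ([A-C], §4.3).

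Over $S'_{\mathbb F}$, an extension of $F$-isocrystals splits as soon as the underlying extension of isocrystals does. Indeed, $\varphi-1$ is surjective on every finite-dimensional isocrystal over $\mathbb F$.

So the two $F$-isocrystals become isomorphic over $S'_{\mathbb F}$. Proposition 3.1.1 then gives a Hodge filtration of $H^{21}(X)$ over $\mathbb F(S')$. This contradicts 7.1.2. ∎
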